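\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\alph*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Db}{\mathbf{D}^{\mathrm{b}}}
\newcommand{\add}{\operatorname{\mathsf{add}}}
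\newcommand{\fmod}{\operatorname{\mathsf{mod}}}
\newcommand{\vect}{\operatorname{\mathsf{vect}}}
\newcommand{\exn}{\operatorname{\mathsf{ex}}_n}
\newcommand{\Pb}{\mathsf{Pb}}
\newcommand{\Po}{\mathsf{Po}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title[$n$-Tilting bundles on projective homogeneous varieties]{The existence of $n$-tilting bundles and $n$-exact categories on projective homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every projective homogeneous variety $X$ of dimension $n$, over any field, has a tilting bundle whose endomorphism algebra has global dimension $n$.
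Its twists by the powers of the canonical bundle generate an $n$-cluster-tilting subcategory of the vector bundles on $X$.
This category is quasi $n$-abelian and we determine all of its $n$-exact structures.
We also obtain a noncommutative crepant resolution of the anticanonical cone over every flag variety, and Orlov's conjecture on the Rouquier dimension for $X$.
The bundle comes from applying Ringel's construction of tilting modules to the excellent filtrations of Polo, van der Kallen and Mathieu.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $n$-exact categories of Jasso \cite{Jas16} axiomatise $n$-cluster-tilting subcategories of exact categories, and Kvamme \cite{Kva25} proved that every weakly idempotent complete one is of this form.
Klapproth \cite{Kla24} classified the $n$-exact structures on an idempotent complete additive category through its functor category and deduced that there is a largest one.
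The largest structure may be split, so these results leave open where interesting $n$-exact categories are to be found.
In \cite{Kla24} geometric objects of dimension $n+1$ are proposed as a source, and the best behaved examples are called \emph{quasi $n$-abelian}.

The model example is the category of sums of line bundles on $\PP^n$, which is $n$-cluster-tilting among all vector bundles by the splitting criterion of Horrocks \cite{Hor64}.
To imitate it on another Fano variety of dimension $n$ one looks for an \emph{$n$-tilting bundle}, that is a tilting bundle whose endomorphism algebra has the smallest possible global dimension $n$, cf.\ \cite{BF12,BH14,HIMO23}.
Such bundles have mostly been found one family at a time, for instance on del Pezzo surfaces \cite{VdB04,NVdB26}.

The most natural generalisations of $\PP^n$ are the flag varieties $G/P$.
For these even the existence of a tilting bundle is an old problem.
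It was solved by Beilinson \cite{Bei78} for projective spaces and by Kapranov \cite{Kap88} for quadrics and for type $A$ in characteristic zero.
Grassmannians in all characteristics are treated in \cite{BLV15,Efi17}, and we refer to \cite{KP16} for other classical types and further history.
Samokhin and van der Kallen \cite{SvdK24} constructed a full exceptional collection on every $G/P$.
Its members are defined as complexes, and they are not shown to form a tilting object.
We solve the problem for all $G/P$ and their twisted forms, in the sharp form which higher homological algebra requires.

\begin{introtheorem}[Theorem~\ref{thm:tilting}]\label{intro:tilting}
Every projective homogeneous variety $X$ of dimension $n$ over a field has a tilting bundle $E$ such that
\[\Ext^i_X(E,E\otimes L)=0\qquad\text{for all $i>0$ and all nef line bundles $L$.}\]
In particular, $E$ is $n$-tilting and $\End_X(E)$ is $n$-representation infinite.
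\end{introtheorem}

It follows that the derived category of $X$ has Rouquier dimension $n$, as conjectured by Orlov \cite{Orl09} for all smooth quasi-projective varieties, see Corollary~\ref{cor:orlov}.
Together with Klapproth's classification, Theorem~\ref{intro:tilting} gives the $n$-exact categories we are after.
In particular, every projective homogeneous variety has a splitting criterion of Horrocks type.

\begin{introtheorem}[Theorem~\ref{thm:nexact}]\label{intro:nexact}
The category $\cC=\add\{E\otimes\omega_X^{j}\mid j\in\ZZ\}$ is $n$-cluster-tilting in the category of vector bundles on $X$.
It is quasi $n$-abelian, and its $n$-exact structures correspond bijectively to the sets of isomorphism classes of its indecomposable objects.
\end{introtheorem}

The $(n+1)$-dimensional object behind $\cC$ is the anticanonical cone over $X$.
It has a noncommutative crepant resolution in the sense of Van den Bergh \cite{VdB04}, and so do many other singularities obtained by collapsing homogeneous bundles.
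For earlier work on such collapsings over Grassmannians see \cite{WZ12}.

\begin{introtheorem}[Theorem~\ref{thm:nccr}]\label{intro:nccr}
Over an algebraically closed field, the anticanonical ring of every flag variety $G/P$ has a noncommutative crepant resolution.
\end{introtheorem}

The proof of Theorem~\ref{intro:tilting} does not distinguish between Dynkin types.
Like \cite{SvdK24}, it starts from the highest weight structure on the representations of a Borel subgroup $B$, which is due to Polo \cite{Pol89} and van der Kallen \cite{vdK89}.
We use the tilting modules of this structure in the sense of Ringel \cite{Rin91}.
(Tilting $B$-modules for a related structure in type $A$ were studied by Watanabe \cite{Wat16}.)
There are infinitely many of them, and at first they only have no \emph{equivariant} extensions.
Our main observation is that a theorem of Mathieu \cite{Mat89,Mat90} forces \emph{all} extensions between the associated bundles to vanish, even after a nef twist of the second argument.
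Finitely many of these bundles then generate the derived category.

We do not prove that the indecomposable summands of $E$ are exceptional.
Thus we leave open whether every $G/P$ has a full strong exceptional collection in characteristic zero.

\section{Conventions and notation}

The following data are fixed for the rest of the paper.

\begin{setup}
Let $k$ be a field and $n$ a positive integer.
Let $G$ be a split simply connected semisimple group over $k$, with a split maximal torus contained in a Borel subgroup $B$, and let $P\supseteq B$ be a parabolic subgroup.
Let $\Lambda$ be the weight lattice, $W$ the Weyl group and $|\cdot|$ a $W$-invariant Euclidean norm on $\Lambda\otimes\mathbb{R}$.
\end{setup}

Parabolic subgroups are smooth.
Modules over algebraic groups are rational and, with the exception of $k[G]$, finite dimensional.
A \emph{projective homogeneous variety} is a $k$-variety with an action of a semisimple group which, after a finite Galois extension of $k$, becomes the quotient of a split group by a parabolic subgroup.
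Such a variety is smooth and its anticanonical bundle is ample.
We write $D$ for the (graded) $k$-linear dual.

\subsection{\texorpdfstring{$B$}{B}-Modules and homogeneous bundles}

In this section we collect the results on algebraic groups that we use.
Our general reference is \cite{Jan03}.

The simple $B$-modules are the characters $k_\nu$ for $\nu\in\Lambda$.
A $B$-module $M$ is the fibre at the base point of a homogeneous bundle $\cL(M)$ on $G/B$.
Likewise a $P$-module $M$ defines a bundle $\cL_P(M)$ on $G/P$.
The projection $\pi\colon G/B\to G/P$ satisfies $R^i\pi_*\cL(M)\cong\cL_P(R^i\ind_B^PM)$ for $B$-modules and $R\pi_*\cL(M)\cong\cL_P(M)$ for $P$-modules.
For $P$-modules $M$ and $N$ we have
\begin{equation}\label{eq:restrict}
\Ext^i_P(M,N)\cong\Ext^i_B(M,N)\qquad\text{for all $i\geq0$,}
\end{equation}
and these spaces are finite dimensional, see \cite[II.4.7 and II.4.10]{Jan03}.

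Put $V(\lambda):=H^0(G/B,\cL(k_\lambda))$ and $\Lambda^+:=\{\lambda\in\Lambda\mid V(\lambda)\neq0\}$.
Defining $\Lambda^+$ in this way spares us a choice of sign for the roots of $B$.
It is the set of weights in a closed Weyl chamber, and we denote its free generators by $\varpi_1,\dots,\varpi_r$.
The nef line bundles on $G/P$ are the $\cL_P(k_\lambda)$ for the characters $\lambda$ of $P$ which lie in $\Lambda^+$.

For $w\in W$ let $S_w\subseteq G/B$ be the closure of $BwB/B$ and let $\partial S_w$ be the reduced union of the $S_x$ with $x<w$ in the Bruhat order.

\begin{definition}\label{def:nabla}
Write $\nu\in\Lambda$ as $\nu=w\lambda$ with $\lambda\in\Lambda^+$ and $w\in W$ of minimal length.
We put $\ell(\nu):=\ell(w)$ and define the $B$-modules
\begin{align*}
\nabla(\nu)&:=H^0(S_w,\cL(k_\lambda)),\\
Q(\nu)&:=\Ker\bigl(\nabla(\nu)\to H^0(\partial S_w,\cL(k_\lambda))\bigr),\\
\Delta(\nu)&:=DQ(-\nu).
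\end{align*}
A \emph{$\nabla$-filtration} of a $B$-module is a filtration whose factors are of the form $\nabla(\nu)$.
We define \emph{$\Delta$-filtrations} in the same way.
\end{definition}

In \cite{vdK93} the $\nabla(\nu)$ are called dual Joseph modules, the $Q(\nu)$ minimal relative Schubert modules, and $\nabla$-filtrations are called excellent.
For $\lambda\in\Lambda^+$ we have $\nabla(\lambda)=k_\lambda$ and $\nabla(w_0\lambda)\cong V(\lambda)$, where $w_0$ is the longest element of $W$.

\begin{theorem}\label{thm:known}
Let $\nu=w\lambda$ be as in Definition~\ref{def:nabla}.
\begin{enumerate}
\item\label{k:weights}
The modules $\nabla(\nu)$ and $Q(\nu)$ have socle $k_\nu$, and $\nabla(\nu)$ is a quotient of $V(\lambda)$.
In particular, their weights have norm at most $|\nu|$.
The weights of norm $|\nu|$ have multiplicity one.
For $\nabla(\nu)$ they are the $x\lambda$ with $x\leq w$, and for $Q(\nu)$ the only one is $\nu$.
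\item\label{k:induction}
For every parabolic subgroup $P'\supseteq B$ we have $R^i\ind_B^{P'}\nabla(\nu)=0$ for $i>0$, and $\ind_B^{P'}\nabla(\nu)\cong\nabla(\nu')$ as $B$-modules for some $\nu'\in W\nu$.
Moreover, $\nabla(\nu)\cong\ind_B^{P_1}\cdots\ind_B^{P_l}k_\lambda$, where $P_1,\dots,P_l$ are the minimal parabolic subgroups given by a reduced word for $w$.
\item\label{k:orthogonal}
\textup{(van der Kallen)} We have $\Ext^i_B(\Delta(\eta),\nabla(\nu))=H^i(B,Q(-\eta)\otimes\nabla(\nu))=0$ for all $\eta\in\Lambda$ and $i>0$.
\item\label{k:mathieu}
\textup{(Mathieu)} If $k$ is algebraically closed and $\mu\in\Lambda^+$, then $\nabla(\nu)\otimes k_\mu$ has a $\nabla$-filtration.
\end{enumerate}
\end{theorem}

Parts \ref{k:weights} and \ref{k:induction} are standard consequences of the Frobenius splitting of Schubert varieties, see \cite[Chapter~2]{vdK93}, \cite[II.14.15]{Jan03} and \cite[Section~3.3]{BK05}.
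For \ref{k:orthogonal} see \cite{vdK89} and \cite[Theorem~3.2.6]{vdK93}.
Part \ref{k:mathieu} was conjectured by Joseph and is proved in \cite{Mat89,Mat90}, see also \cite[Chapter~5]{vdK93}.
These sources work over an algebraically closed field of any characteristic.
All the modules involved commute with extensions of $k$, so \ref{k:weights}--\ref{k:orthogonal} hold over every field.
For \ref{k:mathieu} we check this in Lemma~\ref{lem:closure}.

We fix a total order $\prec$ on $\Lambda$ as follows.
First order the $W$-orbits by increasing norm, and then order the elements of each orbit by increasing $\ell(\nu)$, breaking ties arbitrarily in both steps.
Each weight has finitely many predecessors.
By Theorem~\ref{thm:known}\ref{k:weights}, the module $\Delta(\nu)$ has top $k_\nu$, and
\begin{equation}\label{eq:triangular}
\text{all weights of $\nabla(\nu)/k_\nu$ and of $\Ker(\Delta(\nu)\to k_\nu)$ are $\prec\nu$.}
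\end{equation}

\subsection{\texorpdfstring{$n$}{n}-Exact categories and tilting bundles}

In this section we recall the terms used in the main theorems.
For $n$-kernels, $n$-exact sequences and $n$-exact structures we refer to \cite{Jas16}.

Let $\cC$ be an idempotent complete additive category.
Following \cite{Kla24}, we call $\cC$ \emph{quasi $n$-abelian} if it has $n$-kernels and $n$-cokernels and its $n$-exact sequences, taken all together, form an $n$-exact structure.
Let $\fmod\cC$ be the category of contravariant additive functors from $\cC$ to abelian groups which have a resolution by representable functors.
Let $\exn\cC$ consist of those $M\in\fmod\cC$ with $\pdim M\leq n+1$ and $\Ext^i(M,\cC(-,C))=0$ for all $C\in\cC$ and $0\leq i\leq n$.
Taking $\Ext^{n+1}$ into representable functors is an exact duality $\Tr$ between $\exn\cC$ and $\exn\cC^{\mathrm{op}}$.

For $\sF\subseteq\exn\cC$ let $\Pb(\sF)$ consist of those $M\in\sF$ such that every morphism $M'\to M$ in $\fmod\cC$ has its image and its cokernel in $\sF$.
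Put $\Po(\sF):=\Tr\Pb(\Tr\sF)$.

\begin{theorem}[\cite{Kla24}]\label{thm:klapproth}
Send a conflation $C_{n+1}\to\dots\to C_0$ to the cokernel of $\cC(-,C_1)\to\cC(-,C_0)$.
This induces an inclusion preserving bijection from the $n$-exact structures on $\cC$ to the extension closed subcategories $\sF\subseteq\exn\cC$ with $\Pb(\sF)=\sF=\Po(\sF)$.
\end{theorem}

Let $X$ be a smooth projective variety of dimension $n$.
We write $\vect X$ for its exact category of vector bundles and $\Db(X)$ for its bounded derived category of coherent sheaves.
A subcategory $\cC\subseteq\vect X$ is \emph{$n$-cluster-tilting} if every bundle has a right $\cC$-approximation which is a deflation and a left $\cC$-approximation which is an inflation, and
\begin{align*}
\cC&=\{F\in\vect X\mid\Ext^i_X(\cC,F)=0\text{ for }0<i<n\}\\
&=\{F\in\vect X\mid\Ext^i_X(F,\cC)=0\text{ for }0<i<n\}.
\end{align*}

A vector bundle $E$ is \emph{tilting} if $\Ext^i_X(E,E)=0$ for $i>0$ and $E$ generates $\Db(X)$ as a thick subcategory.
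Then $A:=\End_X(E)$ has finite global dimension and $R\Hom_X(E,-)$ is an equivalence $\Db(X)\to\Db(\fmod A)$, see \cite[Theorem~7.6]{HVdB07}.
We call $E$ \emph{$n$-tilting} if moreover $\gldim A=n$.
A finite dimensional algebra $A$ with $\gldim A\leq n$ is \emph{$n$-representation infinite} if $\mathbb{S}^{-j}(A)[nj]$ is a module for all $j\geq0$, where $\mathbb{S}$ is the Serre functor of $\Db(\fmod A)$, see \cite{HIO14}.

\section{Main results}

\subsection{Tilting modules for parabolic subgroups}

In this section we construct the $P$-modules from which the tilting bundle is built.
The first two lemmas are familiar from the theory of highest weight categories, the second being Donkin's criterion \cite{Don81}.
We deduce them from Theorem~\ref{thm:known}.

\begin{lemma}\label{lem:injective}
If all weights of a $B$-module $M$ are $\preceq\nu$, then $\Ext^i_B(M,\nabla(\nu))=0$ for $i>0$.
\end{lemma}
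\begin{proof}
For $\eta\prec\nu$ we have $\Hom_B(\Delta(\eta),\nabla(\nu))=0$, because the socle of $\nabla(\nu)$ is not a composition factor of $\Delta(\eta)$.
By Theorem~\ref{thm:known}\ref{k:orthogonal} the groups $\Ext^i_B(\Delta(\eta),\nabla(\nu))$ therefore vanish for all $i\geq0$.
Induction on $\eta$ and \eqref{eq:triangular} now give $\Ext^i_B(k_\eta,\nabla(\nu))=0$ for all $\eta\prec\nu$ and $i\geq0$.
Using \eqref{eq:triangular} once more, we obtain $\Ext^i_B(k_\nu,\nabla(\nu))\cong\Ext^i_B(\Delta(\nu),\nabla(\nu))$, which is zero for $i>0$.
This covers all composition factors of $M$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $M$ be a $B$-module.
\begin{enumerate}
\item\label{c:delta} $M$ has a $\Delta$-filtration if and only if $\Ext^1_B(M,\nabla(\eta))=0$ for all $\eta\in\Lambda$.
\item\label{c:nabla} $M$ has a $\nabla$-filtration if and only if $\Ext^1_B(\Delta(\eta),M)=0$ for all $\eta\in\Lambda$.
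\end{enumerate}
\end{lemma}
\begin{proof}
The conditions are necessary by Theorem~\ref{thm:known}\ref{k:orthogonal}.
Suppose that $M\neq0$ satisfies the condition in \ref{c:delta}, and let $\nu$ be minimal with $\Hom_B(M,k_\nu)\neq0$.
Then $M$ has no non-zero morphism to a module whose weights are all $\prec\nu$.
For $\eta\prec\nu$ the outer terms of the exact sequence
\[\Hom_B(M,\nabla(\eta)/k_\eta)\to\Ext^1_B(M,k_\eta)\to\Ext^1_B(M,\nabla(\eta))\]
thus vanish, and so does the middle one.
By \eqref{eq:triangular} a surjection $M\to k_\nu$ lifts to a morphism $M\to\Delta(\nu)$.
The lift is surjective since $\Delta(\nu)$ has top $k_\nu$.
Its kernel again satisfies the condition in \ref{c:delta}, as $\Ext^2_B(\Delta(\nu),\nabla(\eta))=0$ for all $\eta$.
We conclude by induction on $\dim M$.
Reversing all arrows and exchanging $\Delta$ with $\nabla$ proves \ref{c:nabla}.
\end{proof}

\begin{lemma}\label{lem:closure}
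Let $N$ be a $B$-module with a $\nabla$-filtration and let $\mu\in\Lambda^+$.
Then $N\otimes k_\mu$ and $N\otimes V(\mu)$ have $\nabla$-filtrations.
\end{lemma}
\begin{proof}
We may assume that $N=\nabla(w\lambda)$ with $\lambda\in\Lambda^+$.
By Lemma~\ref{lem:criterion}\ref{c:nabla} the existence of a $\nabla$-filtration can be tested over the algebraic closure of $k$.
So the first claim follows from Theorem~\ref{thm:known}\ref{k:mathieu}.

In particular, $V(\mu)\otimes k_\lambda\cong\nabla(w_0\mu)\otimes k_\lambda$ has a $\nabla$-filtration.
As $V(\mu)$ is a $G$-module, the tensor identity and Theorem~\ref{thm:known}\ref{k:induction} give
\[\nabla(w\lambda)\otimes V(\mu)\cong\ind_B^{P_1}\cdots\ind_B^{P_l}\bigl(k_\lambda\otimes V(\mu)\bigr).\]
By Theorem~\ref{thm:known}\ref{k:induction} each $\ind_B^{P_j}$ is exact on modules with a $\nabla$-filtration and preserves this class.
The second claim follows.
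\end{proof}

\begin{definition}
A $P$-module is \emph{tilting} if its restriction to $B$ has both a $\nabla$-filtration and a $\Delta$-filtration.
Let $\Lambda_P$ be the set of those $\nu\in\Lambda$ for which the action of $B$ on $\nabla(\nu)$ extends to $P$.
\end{definition}

Such an extension is unique by \eqref{eq:restrict}.
We now carry out Ringel's construction \cite{Rin91} inside the category of $P$-modules.

\begin{proposition}\label{prop:ringel}
For every $\nu\in\Lambda_P$ there is a tilting $P$-module $T(\nu)$ with a surjection $T(\nu)\to\nabla(\nu)$ whose kernel is filtered by $P$-modules $\nabla(\eta)$ with $\eta\in\Lambda_P$ and $\eta\prec\nu$.
\end{proposition}
\begin{proof}
Let $\eta_1\succ\dots\succ\eta_m$ be the elements of $\Lambda_P$ preceding $\nu$, and put $M_0:=\nabla(\nu)$.
For $j=1,\dots,m$ a basis of $\Ext^1_P(M_{j-1},\nabla(\eta_j))$ defines an extension of $P$-modules
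\[0\to\nabla(\eta_j)^{\oplus d_j}\to M_j\to M_{j-1}\to0\]
for which the connecting map $\Hom_P(\nabla(\eta_j)^{\oplus d_j},\nabla(\eta_j))\to\Ext^1_P(M_{j-1},\nabla(\eta_j))$ is surjective.
By Lemma~\ref{lem:injective} and \eqref{eq:restrict} the module $\nabla(\eta_j)$ has no self-extensions.
Hence $\Ext^1_P(M_j,\nabla(\eta_j))=0$.

Put $T(\nu):=M_m$.
It has the required surjection and a $\nabla$-filtration.
We claim that
\begin{equation}\label{eq:extP}
\Ext^1_P(T(\nu),\nabla(\eta))=0\qquad\text{for all $\eta\in\Lambda_P$.}
\end{equation}
For $\eta\succeq\nu$ this is Lemma~\ref{lem:injective}.
For $\eta=\eta_j$ the same lemma applies to the kernel of $T(\nu)\to M_j$, whose weights are $\prec\eta_j$, and we have just dealt with $M_j$.
This proves \eqref{eq:extP}.

Now let $\eta\in\Lambda$ be arbitrary.
By Theorem~\ref{thm:known}\ref{k:induction} we have $R\ind_B^P\nabla(\eta)\cong\nabla(\eta')$ with $\eta'\in\Lambda_P$.
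Derived Frobenius reciprocity and \eqref{eq:extP} yield
\[\Ext^1_B(T(\nu),\nabla(\eta))\cong\Ext^1_P(T(\nu),\nabla(\eta'))=0.\]
So $T(\nu)$ has a $\Delta$-filtration by Lemma~\ref{lem:criterion}\ref{c:delta}.
\end{proof}

\subsection{Existence of \texorpdfstring{$n$}{n}-tilting bundles}

In this section we pass from modules to bundles and prove Theorem~\ref{intro:tilting}.
The following vanishing result is the key step.
Its extension groups are taken among all coherent sheaves, with no equivariance.

\begin{proposition}\label{prop:vanishing}
Let $T$ and $T'$ be tilting $P$-modules and let $\mu\in\Lambda^+$. Then
\[\Ext^i_{G/P}\bigl(\cL_P(T),\cL_P(T')\otimes\cL_P(\ind_B^Pk_\mu)\bigr)=0\qquad\text{for all $i>0$.}\]
In particular, $\Ext^i_{G/P}(\cL_P(T),\cL_P(T')\otimes L)=0$ for $i>0$ and every nef line bundle $L$.
\end{proposition}
\begin{proof}
Put $N:=T'\otimes k_\mu$.
As $k_\mu=\nabla(\mu)$, Theorem~\ref{thm:known}\ref{k:induction} gives $R\pi_*\cL(k_\mu)\cong\cL_P(\ind_B^Pk_\mu)$.
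By the projection formula the group in question is
\[H^i(G/B,\cL(DT\otimes N))\cong R^i\ind_B^G(DT\otimes N)\cong H^i(B,DT\otimes N\otimes k[G]),\]
see \cite[I.5.12 and I.4.10]{Jan03} for the two isomorphisms.

The regular representation $k[G]$ has a good filtration \cite[II.4.20]{Jan03}.
That is, it is an increasing union of finite dimensional submodules which are filtered by modules $V(\lambda)$ with $\lambda\in\Lambda^+$.
Cohomology commutes with such unions, so it suffices to show that
\[H^i(B,DT\otimes N\otimes V(\lambda))=\Ext^i_B(T,N\otimes V(\lambda))\]
vanishes for $i>0$.
The module $T$ has a $\Delta$-filtration, and $N\otimes V(\lambda)$ has a $\nabla$-filtration by two applications of Lemma~\ref{lem:closure}.
So the vanishing follows from Theorem~\ref{thm:known}\ref{k:orthogonal}.

For the last claim note that $\ind_B^Pk_\mu\cong k_\mu$ if $\mu$ is a character of $P$.
\end{proof}

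\begin{definition}\label{def:E}
Let $\Sigma\subseteq\Lambda$ be the union of the $W$-orbits of the weights $\sum_{i\in I}\varpi_i$, where $I$ runs through the subsets of $\{1,\dots,r\}$.
We define the vector bundle
\[E_P:=\bigoplus_{\nu\in\Sigma\cap\Lambda_P}\cL_P(T(\nu))\]
on $G/P$.
\end{definition}

The weight $0$ is the smallest one, so $T(0)=k$ and $\cO_{G/P}$ is a summand of $E_P$.

\begin{lemma}\label{lem:generation}
The bundle $E_P$ generates $\Db(G/P)$ as a thick subcategory.
\end{lemma}
\begin{proof}
Let $\cT$ be the thick subcategory generated by $E_P$, and put $\Phi(M):=R\pi_*\cL(M)$ for a $B$-module $M$.
Every line bundle on $G/P$ is of the form $\Phi(k_\nu)$, and line bundles generate $\Db(G/P)$ by \cite[Theorem~4]{Orl09}.
So it is enough to show that $\Phi(k_\nu)\in\cT$ for all $\nu$.

We use induction on the $W$-orbits.
Fix $\lambda\in\Lambda^+$ and assume that $\Phi(M)\in\cT$ whenever all weights of $M$ lie in orbits preceding $W\lambda$.
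It suffices to find for each $\nu\in W\lambda$ a $B$-module $M_\nu$ with $\Phi(M_\nu)\in\cT$ whose largest weight is $\nu$, with multiplicity one.
Indeed, $\Phi$ turns short exact sequences into triangles, so going through $W\lambda$ in increasing order then gives $\Phi(k_\nu)\in\cT$.

Suppose first that $\lambda\in\Sigma$.
Going through $W\lambda\cap\Lambda_P$ in increasing order, Proposition~\ref{prop:ringel} and our assumption show that $\cL_P(\nabla(\nu'))\in\cT$ for all $\nu'\in W\lambda\cap\Lambda_P$.
By Theorem~\ref{thm:known}\ref{k:induction} every $\Phi(\nabla(\nu))$ with $\nu\in W\lambda$ is one of these bundles.
So we can take $M_\nu:=\nabla(\nu)$.

Suppose now that $\lambda\notin\Sigma$.
Then some $\varpi_i$ has coefficient at least $2$ in $\lambda$.
Hence $\lambda':=\lambda-\varpi_i$ lies in $\Lambda^+$, has the same stabiliser in $W$ as $\lambda$, and satisfies $|\lambda'|<|\lambda|$.
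For $\nu=w\lambda$ with $w$ of minimal length put
\[M_\nu:=\nabla(w\lambda')\otimes V(\varpi_i).\]
As $V(\varpi_i)$ is a $G$-module, $\Phi(M_\nu)$ is a sum of copies of $\Phi(\nabla(w\lambda'))$ and thus lies in $\cT$.
The module $M_\nu$ is a quotient of $V(\lambda')\otimes V(\varpi_i)$.
In this tensor product the only weights of norm at least $|\lambda|$ are the $x\lambda$ with $x\in W$, and the weight space of $x\lambda$ is the tensor product of the lines of weights $x\lambda'$ and $x\varpi_i$.
By Theorem~\ref{thm:known}\ref{k:weights} the ones that survive in $M_\nu$ are the $x\lambda$ with $x\leq w$.
So $\nu$ is the largest weight of $M_\nu$ and has multiplicity one.
\end{proof}

\begin{theorem}\label{thm:tilting}
Let $X$ be a projective homogeneous variety of dimension $n$ over $k$.
There is a tilting bundle $E$ on $X$ with $\cO_X\in\add E$ such that
\begin{equation}\label{eq:nef}
\Ext^i_X(E,E\otimes L)=0\qquad\text{for all $i>0$ and all nef line bundles $L$.}
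\end{equation}
It is $n$-tilting and $\End_X(E)$ is $n$-representation infinite.
For $X=G/P$ one can take $E=E_P$.
\end{theorem}
\begin{proof}
For $X=G/P$ the first statement is Proposition~\ref{prop:vanishing} together with Lemma~\ref{lem:generation}.

In general we may assume that the acting group is simply connected.
Choose a finite Galois extension $K/k$ over which it becomes a split group $G$ with $X_K\cong G/P$.
Let $p\colon X_K\to X$ be the projection, form $E_P$ over $K$, and put $E:=p_*E_P$.
Every $F\in\Db(X)$ is a summand of $p_*p^*F$.
Hence $E$ generates $\Db(X)$ and has $\cO_X$ as a summand.
We have $p^*E\cong\bigoplus_\sigma\sigma^*E_P$, where $\sigma$ runs through the Galois group.

Each $\sigma$ acts semilinearly and compatibly on $G$ and $X_K$.
The group $G(K)$ acts transitively on the pairs consisting of a $K$-point of $X_K$ and a Borel $K$-subgroup fixing it.
So after composing $\sigma$ with the action of an element of $G(K)$, we may assume that it preserves $B$, $P$ and the base point.
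This does not change the isomorphism class of $\sigma^*E_P$, as that bundle is homogeneous.
Now $\sigma$ permutes the Schubert varieties of $G/B$ and the line bundles $\cL(k_\lambda)$ with $\lambda\in\Lambda^+$.
Twisting by $\sigma$ therefore permutes the modules $\nabla(\nu)$ as well as the modules $\Delta(\nu)$, and so it preserves tilting $P$-modules.
It follows that $p^*E\cong\cL_P(T)$ for a tilting $P$-module $T$.
Proposition~\ref{prop:vanishing} and flat base change give \eqref{eq:nef}.

The remaining claims follow by a known argument, cf.\ \cite{BF12,BH14}.
Put $A:=\End_X(E)$.
The equivalence $\Db(X)\simeq\Db(\fmod A)$ identifies $-\otimes\omega_X[n]$ with $\mathbb{S}$.
Thus $\mathbb{S}^{-j}(A)[nj]\cong R\Hom_X(E,E\otimes\omega_X^{-j})$, which is a module for $j\geq0$ by \eqref{eq:nef}.
As $\gldim A$ is finite, it is the largest $i$ for which
\[\Ext^i_A(DA,A)\cong\Ext^{i-n}_X(E,E\otimes\omega_X^{-1})\]
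is non-zero.
By \eqref{eq:nef} this group vanishes for $i\neq n$, so $\gldim A=n$.
\end{proof}

\begin{remark}
The category $\add E_P$ does not depend on any choices.
Indeed, let $T$ be any tilting $P$-module.
By Proposition~\ref{prop:vanishing} the bundle $\cL_P(T)$ corresponds to an $A$-module $M$ with $\Ext^i_A(M,A)=0$ for $i>0$.
As $\pdim M<\infty$, this module is projective, so $\cL_P(T)\in\add E_P$.
Comparing Grothendieck groups shows that $\add E_P$ has $|W|/|W_P|$ indecomposable objects, where $W_P$ is the Weyl group of $P$.

If $\lambda$ is minuscule, then $\Delta(\eta)=k_\eta$ for all $\eta\in W\lambda$, so $\nabla(\nu)$ is already tilting for $\nu\in W\lambda\cap\Lambda_P$.
On $\PP^n$ these modules give Beilinson's bundles $\Omega^j(j+1)$ for $0\leq j\leq n$.
\end{remark}

\begin{corollary}\label{cor:orlov}
If $X$ is a projective homogeneous variety of dimension $n$, then $\Db(X)$ has Rouquier dimension $n$.
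\end{corollary}
\begin{proof}
The Rouquier dimension of $\Db(X)$ is at least $\dim X$ by \cite[Theorem~7.17]{Rou08}.
That of $\Db(\fmod A)$ is at most $\gldim A$ by \cite[Proposition~2.6]{KK06}.
\end{proof}

\subsection{The associated \texorpdfstring{$n$}{n}-exact categories}

In this section $X$ and $E$ are as in Theorem~\ref{thm:tilting}.
We write $F(j):=F\otimes\omega_X^{-j}$ and put
\[\cC:=\add\{E(j)\mid j\in\ZZ\},\qquad R:=\bigoplus_{j\geq0}H^0(X,\cO_X(j)),\qquad\Pi:=\bigoplus_{j\in\ZZ}\Hom_X(E,E(j)).\]
The passage from $n$-tilting bundles to $n$-cluster-tilting subcategories follows the pattern of \cite{Iya07,HIMO23}.
We give the proofs, because we also need to identify $\exn\cC$.

By \eqref{eq:nef} and Serre duality we have
\begin{equation}\label{eq:cohomology}
\Ext^i_X(E,E(j))=0\qquad\text{unless $i=0$ and $j\geq0$, or $i=n$ and $j<0$.}
\end{equation}
So $\Pi$ is non-negatively graded, with $\Pi_0=A:=\End_X(E)$.
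As $\omega_X^{-1}$ is ample, $R$ is a finitely generated $k$-algebra of dimension $n+1$.
Let $\fm:=R_{>0}$.
For a vector bundle $F$ the graded right $\Pi$-module $\Gamma(F):=\bigoplus_{j\in\ZZ}\Hom_X(E,F(j))$ is finitely generated over $R$, and its local cohomology is
\begin{equation}\label{eq:local}
H^0_\fm(\Gamma(F))=H^1_\fm(\Gamma(F))=0,\qquad H^{i+1}_\fm(\Gamma(F))\cong\bigoplus_{j\in\ZZ}\Ext^i_X(E,F(j))\quad(i\geq1).
\end{equation}
In particular, $\Pi=\Gamma(E)$ is noetherian.
Evaluation at the objects $E(-j)$ identifies $\fmod\cC$ with the category of finitely generated graded right $\Pi$-modules.
The representable functors become the projective modules, and the restriction of $\Hom_X(-,F)$ to $\cC$ becomes $\Gamma(F)$.

\begin{lemma}\label{lem:regular}
Every non-zero $M\in\fmod\cC$ satisfies $\pdim M=n+1-\depth_RM$.
The category $\exn\cC$ consists precisely of the finite dimensional graded $\Pi$-modules.
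The analogous statements hold for $\cC^{\mathrm{op}}$.
\end{lemma}
\begin{proof}
Consider the right derived functor of $F\mapsto\bigoplus_{j\geq0}\Hom_X(E,F(j))$, with values in the derived category of graded $\Pi$-modules.
By \eqref{eq:cohomology} it sends $E$ to $\Pi$, and $E(1)$ to a degree shift of $\Pi_{>0}$.
As $E(1)$ lies in the thick subcategory generated by $E$, the module $\Pi_{>0}$ has finite projective dimension.
So does $A=\Pi/\Pi_{>0}$.
The simple graded $\Pi$-modules are degree shifts of the simple $A$-modules, and $\gldim A<\infty$.
Hence they have bounded projective dimension.
Computing $\operatorname{Tor}$ with minimal graded resolutions shows that $\Pi$ has finite graded global dimension on both sides.

Choose a graded Noether normalisation $S\subseteq R$, with canonical module $\omega_S$.
By \eqref{eq:cohomology} and \eqref{eq:local} the $S$-module $\Pi$ has depth $n+1$, so it is free.
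Local duality and Serre duality give isomorphisms of graded right $\Pi$-modules
\[\Hom_S(\Pi,\omega_S)\cong DH^{n+1}_\fm(\Pi)\cong\Pi(-1).\]
Taking extension groups of all degrees together, we obtain
\begin{equation}\label{eq:duality}
\Ext^i_\Pi(M,\Pi(-1))\cong\Ext^i_S(M,\omega_S)\cong DH^{n+1-i}_\fm(M).
\end{equation}
As $\pdim M$ is finite, it is the largest $i$ for which the left hand side is non-zero.
This proves the formula for $\pdim M$.
Moreover, \eqref{eq:duality} vanishes for $0\leq i\leq n$ if and only if $H^j_\fm(M)=0$ for all $j>0$, that is if and only if $M$ is finite dimensional.

Finally, dualising bundles identifies $\cC^{\mathrm{op}}$ with the category formed in the same way from $E^\vee$, which is again a tilting bundle satisfying \eqref{eq:nef}.
\end{proof}

\begin{theorem}\label{thm:nexact}
Let $X$ be a projective homogeneous variety of dimension $n$ and let $\cC$ be as above.
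\begin{enumerate}
\item\label{n:ct} The subcategory $\cC\subseteq\vect X$ is $n$-cluster-tilting.
In particular, a vector bundle $F$ lies in $\cC$ if and only if $H^i(X,E^\vee\otimes F(j))=0$ for all $0<i<n$ and $j\in\ZZ$.
\item\label{n:all} There is an inclusion preserving bijection between the $n$-exact structures on $\cC$ and the sets of isomorphism classes of indecomposable objects of $\cC$.
\item\label{n:max} The category $\cC$ is quasi $n$-abelian.
The conflations of its maximal $n$-exact structure are the exact sequences of bundles $0\to C_{n+1}\to\dots\to C_0\to0$ with terms in $\cC$.
Every indecomposable object of $\cC$ is the last term of a non-split conflation.
\end{enumerate}
\end{theorem}
\begin{proof}
We show \ref{n:ct}.
Let $F$ be a vector bundle.
Finitely many homogeneous generators of $\Gamma(F)$ define a right $\cC$-approximation of $F$.
It is surjective, because $\cC$ contains all $\cO_X(j)$ and $\cO_X(1)$ is ample.
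Applying this to $E^\vee$ and $F^\vee$ and dualising gives a left $\cC$-approximation which is an inflation.

By Serre duality, $\Ext^i_X(\cC,F)$ vanishes for all $0<i<n$ if and only if $\Ext^i_X(F,\cC)$ does.
By \eqref{eq:cohomology} this holds for $F\in\cC$.
Conversely, suppose that it holds for $F\neq0$.
Then $\Gamma(F)$ has depth $n+1$ by \eqref{eq:local}, so it is projective by Lemma~\ref{lem:regular}.
By the Yoneda lemma there is a morphism $C\to F$ with $C\in\cC$ which induces an isomorphism $\Gamma(C)\to\Gamma(F)$.
In particular, $H^0(X,C(j))\to H^0(X,F(j))$ is bijective for all $j$.
Hence $C\cong F$.

We show \ref{n:all}.
By Lemma~\ref{lem:regular} the category $\exn\cC$ consists of the objects of finite length in $\fmod\cC$.
So $\Pb(\sF)=\sF$ holds if and only if $\sF$ is closed under subobjects and quotients.
The same is true for $\cC^{\mathrm{op}}$, and the exact duality $\Tr$ exchanges subobjects with quotients.
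Hence $\Po(\sF)=\sF$ is the same condition.
By Theorem~\ref{thm:klapproth} the $n$-exact structures on $\cC$ therefore correspond to the Serre subcategories of the length category $\exn\cC$.
These correspond to the sets of isomorphism classes of simple objects, and the simple objects are the tops of the functors $\cC(-,C)$ for indecomposable $C$.

We show \ref{n:max}.
The Serre subcategory $\sF=\exn\cC$ corresponds to the class of all $n$-exact sequences, which is thus an $n$-exact structure.
For a morphism $f$ in $\cC$ the kernel of $\cC(-,f)$ has projective dimension at most $n-1$ by Lemma~\ref{lem:regular}.
A projective resolution of it is an $n$-kernel of $f$.
Dually, $f$ has an $n$-cokernel.
So $\cC$ is quasi $n$-abelian.

If $C_\bullet$ is an $n$-exact sequence, then $\Gamma(C_\bullet)$ has finite dimensional homology.
Hence $H^0(X,C_\bullet(j))$ is exact for $j\gg0$, and $C_\bullet$ is an exact sequence of bundles.
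Conversely, let $C_\bullet$ be exact and let $K_i$ be the image of $C_{i+1}\to C_i$.
Starting from $K_n\cong C_{n+1}$, descending induction and \eqref{eq:cohomology} give $\Ext^j_X(\cC,K_i)=0$ for $0<j<i\leq n$.
So $0\to\cC(-,C_{n+1})\to\dots\to\cC(-,C_0)$ is exact.
Together with the dual argument this shows that $C_\bullet$ is $n$-exact.
Finally, for indecomposable $C$ the minimal projective resolution of the top of $\cC(-,C)$ is a non-split conflation ending in $C$.
\end{proof}

\subsection{Noncommutative crepant resolutions}

In this section we pull $E_P$ back to total spaces of homogeneous bundles.
Recall from \cite{VdB04} that a \emph{noncommutative crepant resolution} of a normal Gorenstein domain $R$ is an algebra $\End_R(M)$, with $M\neq0$ reflexive, which has finite global dimension and is maximal Cohen--Macaulay over $R$.
We use the following result of Iyama and Wemyss \cite[Theorem~1.5]{IW14}.
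If $Y\to\Spec R$ is a projective crepant resolution of a normal Gorenstein variety, then a ring which is derived equivalent to $Y$ is a noncommutative crepant resolution of $R$.

\begin{theorem}\label{thm:nccr}
Let $k$ be algebraically closed and let $\cV$ be a globally generated vector bundle on $X=G/P$.
Assume that $\cV$ is a direct sum of line bundles, or that $\operatorname{char}k=0$ and $\cV=\cL_P(M)$ for a semisimple $P$-module $M$.
Let $q\colon Y\to X$ be the total space of $\cV^\vee$ and put $R_Y:=H^0(Y,\cO_Y)$.
\begin{enumerate}
\item\label{y:tilting} The bundle $q^*E_P$ is a tilting bundle on $Y$.
\item\label{y:nccr} If $\det\cV\cong\omega_X^{-1}$ and $f\colon Y\to\Spec R_Y$ is birational, then $R_Y$ is Gorenstein and $\End_Y(q^*E_P)$ is a noncommutative crepant resolution of $R_Y$.
\end{enumerate}
In particular, $\Pi$ is a noncommutative crepant resolution of the anticanonical ring of $X$.
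\end{theorem}
\begin{proof}
We claim that every $\Sym^j\cV$ is a direct sum of bundles $\cL_P(\ind_B^Pk_\mu)$ with $\mu\in\Lambda^+$.
This is clear if $\cV$ is a sum of line bundles.
In the other case $\Sym^jM$ is semisimple, and every simple $P$-module is of the form $\ind_B^Pk_\mu$ by the Borel--Weil theorem.
A summand $\cL_P(\ind_B^Pk_\mu)$ of $\Sym^j\cV$ is globally generated.
Its space of sections $V(\mu)$ is thus non-zero, so $\mu\in\Lambda^+$.

By the claim and Proposition~\ref{prop:vanishing} we have
\[\Ext^i_Y(q^*E_P,q^*E_P)\cong\bigoplus_{j\geq0}\Ext^i_X(E_P,E_P\otimes\Sym^j\cV)=0\qquad\text{for $i>0$.}\]
The thick subcategory generated by $q^*E_P$ contains the pullbacks of all line bundles on $X$.
As $q$ is affine, these include all powers of an ample line bundle on $Y$, which generate $\Db(Y)$ by \cite[Theorem~4]{Orl09}.
This proves \ref{y:tilting}.

Since $\cV$ is globally generated, $Y$ is closed in $X\times DH^0(X,\cV)$.
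So $R_Y$ is a finitely generated normal domain and $f$ is projective.
As $\cO_Y$ is a summand of $q^*E_P$, part \ref{y:tilting} gives $Rf_*\cO_Y\cong R_Y$.
Under the assumptions of \ref{y:nccr} we have $\omega_Y\cong q^*(\omega_X\otimes\det\cV)\cong\cO_Y$.
By Grothendieck duality the dualising complex of $R_Y$ is then a shift of $Rf_*\omega_Y\cong R_Y$.
Hence $R_Y$ is Gorenstein and $f$ is a crepant resolution.
By \ref{y:tilting} and \cite[Theorem~7.6]{HVdB07} the variety $Y$ is derived equivalent to $\End_Y(q^*E_P)$, so \ref{y:nccr} follows from the result of Iyama and Wemyss.

For $\cV=\omega_X^{-1}$ the morphism $f$ is an isomorphism away from the zero section, and $\End_Y(q^*E_P)=\Pi$.
\end{proof}

\begin{remark}
For $\cV=\omega_X^{-1}$ the ring $R_Y=R$ is an isolated Gorenstein singularity of dimension $n+1$, and $\Pi=\End_R(M)$ for $M:=\bigoplus_jH^0(X,E_P(j))$.
As $\cO_X$ is a summand of $E_P$, the module $M$ has $R$ as a summand and is a summand of $\Pi$, so it is maximal Cohen--Macaulay.
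By \cite[Theorem~5.2.1]{Iya07} its completion at $\fm$ is therefore $n$-cluster-tilting among the maximal Cohen--Macaulay modules over the completion of $R$.

In characteristic zero Theorem~\ref{thm:nccr} also applies to the tangent bundle of a cominuscule flag variety $X$.
So the cotangent bundle of such an $X$ has a tilting bundle which is pulled back from $X$.
\end{remark}

\begin{thebibliography}{HIMO23}

\bibitem[Bei78]{Bei78}
Alexander Beilinson,
\emph{Coherent sheaves on $\PP^n$ and problems of linear algebra},
Functional Analysis and its Applications, \textbf{12}:214--216, 1978.

\bibitem[BF12]{BF12}
Matthew Ballard and David Favero,
\emph{Hochschild dimensions of tilting objects},
International Mathematics Research Notices, \textbf{2012}(11):2607--2645, 2012.

\bibitem[BH14]{BH14}
Ragnar-Olaf Buchweitz and Lutz Hille,
\emph{Higher representation-infinite algebras from geometry},
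Oberwolfach Reports, \textbf{11}, 2014.

\bibitem[BK05]{BK05}
Michel Brion and Shrawan Kumar,
\emph{Frobenius splitting methods in geometry and representation theory},
Progress in Mathematics 231, Birkh\"auser, 2005.

\bibitem[BLV15]{BLV15}
Ragnar-Olaf Buchweitz, Graham Leuschke and Michel Van den Bergh,
\emph{On the derived category of Grassmannians in arbitrary characteristic},
Compositio Mathematica, \textbf{151}:1242--1264, 2015.

\bibitem[Don81]{Don81}
Stephen Donkin,
\emph{A filtration for rational modules},
Mathematische Zeitschrift, \textbf{177}:1--8, 1981.

\bibitem[Efi17]{Efi17}
Alexander Efimov,
\emph{Derived categories of Grassmannians over integers and modular representation theory},
Advances in Mathematics, \textbf{304}:179--226, 2017.

\bibitem[HIMO23]{HIMO23}
Martin Herschend, Osamu Iyama, Hiroyuki Minamoto and Steffen Oppermann,
\emph{Representation theory of Geigle--Lenzing complete intersections},
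Memoirs of the American Mathematical Society, \textbf{285}(1412), 2023.

\bibitem[HIO14]{HIO14}
Martin Herschend, Osamu Iyama and Steffen Oppermann,
\emph{$n$-representation infinite algebras},
Advances in Mathematics, \textbf{252}:292--342, 2014.

\bibitem[Hor64]{Hor64}
Geoffrey Horrocks,
\emph{Vector bundles on the punctured spectrum of a local ring},
Proceedings of the London Mathematical Society, \textbf{14}:689--713, 1964.

\bibitem[HVdB07]{HVdB07}
Lutz Hille and Michel Van den Bergh,
\emph{Fourier--Mukai transforms},
in: Handbook of tilting theory, London Mathematical Society Lecture Note Series 332, 147--177, 2007.

\bibitem[IW14]{IW14}
Osamu Iyama and Michael Wemyss,
\emph{Singular derived categories of $\mathbb{Q}$-factorial terminalizations and maximal modification algebras},
Advances in Mathematics, \textbf{261}:85--121, 2014.

\bibitem[Iya07]{Iya07}
Osamu Iyama,
\emph{Auslander correspondence},
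Advances in Mathematics, \textbf{210}:51--82, 2007.

\bibitem[Jan03]{Jan03}
Jens Carsten Jantzen,
\emph{Representations of algebraic groups},
second edition, Mathematical Surveys and Monographs 107, American Mathematical Society, 2003.

\bibitem[Jas16]{Jas16}
Gustavo Jasso,
\emph{$n$-Abelian and $n$-exact categories},
Mathematische Zeitschrift, \textbf{283}:703--759, 2016.

\bibitem[Kap88]{Kap88}
Mikhail Kapranov,
\emph{On the derived categories of coherent sheaves on some homogeneous spaces},
Inventiones Mathematicae, \textbf{92}:479--508, 1988.

\bibitem[KK06]{KK06}
Henning Krause and Dirk Kussin,
\emph{Rouquier's theorem on representation dimension},
Contemporary Mathematics, \textbf{406}:95--103, 2006.

\bibitem[Kla24]{Kla24}
Carlo Klapproth,
\emph{On $n$-exact categories I: The existence and uniqueness of maximal $n$-exact structures},
Preprint, arXiv:2410.05242, 2024.

\bibitem[KP16]{KP16}
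Alexander Kuznetsov and Alexander Polishchuk,
\emph{Exceptional collections on isotropic Grassmannians},
Journal of the European Mathematical Society, \textbf{18}:507--574, 2016.

\bibitem[Kva25]{Kva25}
Sondre Kvamme,
\emph{Higher extension closure and $d$-exact categories},
Preprint, arXiv:2502.21064, 2025.

\bibitem[Mat89]{Mat89}
Olivier Mathieu,
\emph{Filtrations of $B$-modules},
Duke Mathematical Journal, \textbf{59}:421--442, 1989.

\bibitem[Mat90]{Mat90}
Olivier Mathieu,
\emph{Filtrations of $G$-modules},
Annales Scientifiques de l'\'Ecole Normale Sup\'erieure, \textbf{23}:625--644, 1990.

\bibitem[NVdB26]{NVdB26}
Anya Nordskova and Michel Van den Bergh,
\emph{NCCRs of cones over del Pezzo surfaces},
Preprint, arXiv:2604.11319, 2026.

\bibitem[Orl09]{Orl09}
Dmitri Orlov,
\emph{Remarks on generators and dimensions of triangulated categories},
Moscow Mathematical Journal, \textbf{9}(1), 2009.

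\bibitem[Pol89]{Pol89}
Patrick Polo,
\emph{Vari\'et\'es de Schubert et excellentes filtrations},
Ast\'erisque, \textbf{173--174}:281--311, 1989.

\bibitem[Rin91]{Rin91}
Claus Michael Ringel,
\emph{The category of modules with good filtrations over a quasi-hereditary algebra has almost split sequences},
Mathematische Zeitschrift, \textbf{208}:209--223, 1991.

\bibitem[Rou08]{Rou08}
Rapha\"el Rouquier,
\emph{Dimensions of triangulated categories},
Journal of K-Theory, \textbf{1}:193--256, 2008.

\bibitem[SvdK24]{SvdK24}
Alexander Samokhin and Wilberd van der Kallen,
\emph{Highest weight category structures on $\mathrm{Rep}(B)$ and full exceptional collections on generalized flag varieties over $\ZZ$},
Preprint, arXiv:2407.13653, 2024.

\bibitem[VdB04]{VdB04}
Michel Van den Bergh,
\emph{Non-commutative crepant resolutions},
in: The legacy of Niels Henrik Abel, Springer, 749--770, 2004.

\bibitem[vdK89]{vdK89}
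Wilberd van der Kallen,
\emph{Longest weight vectors and excellent filtrations},
Mathematische Zeitschrift, \textbf{201}:19--31, 1989.

\bibitem[vdK93]{vdK93}
Wilberd van der Kallen,
\emph{Lectures on Frobenius splittings and $B$-modules},
Tata Institute of Fundamental Research, Springer, 1993.

\bibitem[Wat16]{Wat16}
Masaki Watanabe,
\emph{Kra\'skiewicz--Pragacz modules and Ringel duality},
Journal of Algebra, \textbf{468}:1--23, 2016.

\bibitem[WZ12]{WZ12}
Jerzy Weyman and Gufang Zhao,
\emph{Noncommutative desingularization of orbit closures for some representations of $GL_n$},
Preprint, arXiv:1204.0488, 2012.

\end{thebibliography}

\end{document}
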